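\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cH}{{\cal H}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cW}{{\cal W}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\begin{document}

\begin{center}
{\bf Coupled electrostatic waves in the limit of weak instability:\\
amplitude equations to all orders and the failure of saturation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf ABSTRACT}
\begin{quote}
We study a smooth multi-species Vlasov plasma with any finite number of
unstable waves whose growth rates are of order $\gamma\to0^+$. The coupled
amplitude equations are shown to converge, uniformly in $\gamma$, at amplitudes
of order $\gamma^{5/2}$ for mobile ions and $\gamma^2$ for fixed ions. No
spatial resonance forces a smaller scale at any order, and the field is a
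superposition of exact single waves up to a vanishing relative error. The
resonance previously thought to suppress the shorter of two waves cannot occur.
We then prove that $\gamma^{5/2}$ is not in general a saturation level. When a
cubic coefficient is real and positive, as at the onset of an ion-driven
instability, arbitrarily small perturbations grow to a field strength
independent of $\gamma$. For a single critical wave the threshold equilibrium
is nonlinearly unstable whenever this coefficient is nonzero.
\end{quote}

\tableofcontents

\section{Introduction}

Crawford and Jayaraman showed that the amplitude equation for one unstable
electrostatic wave is finite at every order as the growth rate $\gamma$ tends to
zero, provided the amplitude is scaled by $\gamma^\beta$ with $\beta=5/2$
(henceforth (I)).\cite{cj} For fixed ions the exponent is $\beta=2$.\cite{c95}
Crawford and Knobloch carried the calculation to third order for two waves
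(henceforth (II)).\cite{ck} They concluded that both waves saturate at the
single mode level, unless $k_2=2k_1$ and the phase velocities are equal, in which
case the short wave is held to order $\gamma^3$. They left open whether couplings of
higher order force further scalings. All of these expansions are formal.

Later work has cast doubt on the interpretation of $\gamma^{5/2}$ as a
saturation level. Using matched asymptotics and simulations of one wave,
Balmforth and Kerswell found that for mass ratios of order one nonlinearity
sets in at this level but does not stop the growth.\cite{bk} The relevant model
is a cubic equation with memory, derived for shear flows by
Hickernell\cite{hick} and for kinetic instabilities by Berk, Breizman and
Pekker.\cite{bbp} Its explosive self-similar solutions have been studied
asymptotically and numerically,\cite{gl,bbp} as has a two-mode
version.\cite{zal} For the Vlasov equation itself, nonlinear instability is
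proved at a fixed growth rate, with an escape level that depends on the
equilibrium.\cite{gs} We know of no earlier proof that the growth passes the level
$\gamma^{5/2}$.

In this paper we obtain the following results for the full Vlasov--Poisson
system. The exceptional resonance of (II) is incompatible with the dispersion
relation (Lemma \ref{lem:sep}). For any number of waves and any spatial
resonances, the single mode scaling controls all orders, the expansions
converge, and the waves decouple at an explicit rate (Theorem \ref{th:all}). This
answers the question left open in (II). The predicted saturation, however, is
false in general. For a class of equilibria which includes a two-wave problem of
the type treated in (II), the unstable manifold reaches fields of order one, so
that no law $\gamma^\beta$ with $\beta>0$ can hold (Theorem \ref{th:jump}).
Finally, a generic threshold equilibrium with mobile ions is itself nonlinearly
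unstable (Theorem \ref{th:thr}).

We work in the time domain and do not count poles. Three of our tools come from
the theory of Landau damping: data prescribed at infinite time, a Volterra
equation for the field, and analytic norms whose radius depends on
time.\cite{cm,mv} The new ingredients are an estimate for the couplings that is
uniform in the order, and a comparison argument that controls the phase of the
wave during explosive growth.

The rest of this introduction fixes notation and treats the linear problem.
Section \ref{sec:gen} derives exact equations for the amplitudes, and Section
\ref{sec:sing} bounds their singularities. The scalings are established in
Section \ref{sec:scal}. Section \ref{sec:beyond} follows the waves to larger
amplitude.

\subsection{Notation}

We use the model of (II), with finitely many species and with units in which the
spatial period is $2\pi$:
\begin{equation}
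\partial_tF^{(s)}+v\,\partial_xF^{(s)}+\kappa^{(s)}E\,\partial_vF^{(s)}=0,\qquad
\partial_xE=\sum_s\int dv\,F^{(s)}.\label{vp}
\end{equation}
Here $F^{(s)}$ is the charge distribution of species $s$ and $\kappa^{(s)}$ its
charge-to-mass ratio. Electrons have $\kappa^{(e)}=-1$ and fixed ions have
$\kappa^{(s)}=0$. The field is $E=\sum_{l\ne0}E_l(t)e^{ilx}$. A neutral
equilibrium $F_0(v)$ enters through the functions
\[
g_n(v)=\sum_s(\kappa^{(s)})^n\,\partial_vF_0^{(s)}(v).
\]
We write $\hat g(\xi)=\int e^{-i\xi v}g\,dv$, and $\hat F(t,l,\xi)$ for this
transform of the $l$th Fourier component of $F$. For kernels on $u>0$ we set
$\tilde K(\lambda)=\int_0^\infty e^{-\lambda u}K\,du$ and
$(K*E)(t)=\int_0^\infty K(u)E(t-u)\,du$. Constants $C$ are independent of
$\gamma$, of time, and of the order $n$. The notation $X\asymp Y$ means
$X/C\le Y\le CX$.

\subsection{Linear theory and the resonance condition}

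For $l\ge1$ the growing modes have eigenvalues $\lambda=-ilz$, where
$\im z>0$ and $\Lambda_l(z)=0$, with
\begin{equation}
\Lambda_l(z)=1-\frac{G(z)}{l^2},\qquad G(z)=\int dv\,\frac{g_1(v)}{v-z}.\label{disp}
\end{equation}
The function $G$ extends smoothly to $\im z\ge0$. It and its derivatives are
$O((1+|z|)^{-2})$, and $\im G=\pi g_1$ on the real axis. Throughout, the limit of
weak instability has the following meaning.

\medskip\noindent{\bf (H)} As $\gamma\to0^+$ the $\kappa^{(s)}$ converge, and $F_0$
converges in the Schwartz class to a threshold equilibrium. At threshold the
equations $\Lambda_l(z)=0$, $l\ge1$, have altogether $N$ roots in $\im z\ge0$, all
real and simple. For $\gamma>0$ these move to $z_j=v_j+i\gamma_j/k_j$, with
$l=k_j$. Here $\max_j\gamma_j=\gamma$ and $\min_j\gamma_j\ge\gamma/M$ for a fixed $M$.
\medskip

The $k_j$ need not be distinct, so counter-propagating waves are included. We
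always take $\gamma$ sufficiently small.

\begin{lemma}\label{lem:sep}
There is $d>0$ such that $|v_i-v_j|\ge d$ for $1\le i<j\le N$.
\end{lemma}
\begin{proof}
At threshold $G(v_j)=k_j^2$, and $G$ does not depend on the wavenumber. Hence
$v_i=v_j$ forces $k_i=k_j$, and the two roots are the same. The claim follows by
continuity.
\end{proof}

Thus the cases of (II) with $k_2>k_1$ and $v_1=v_2$ are empty. They include the
case of two real eigenvalues and every case in which a modified exponent was
found. A beam whose width shrinks with $\gamma$ escapes the lemma. It also lies
outside the pole counting of (II), which needs a smooth limit, and we do not
treat it.

We label the conjugate modes by negative indices. Thus $k_{-j}=-k_j$,
$v_{-j}=v_j$, $\gamma_{-j}=\gamma_j$, and $\lambda_j=\gamma_j-ik_jv_j$ for
$j=\pm1,\dots,\pm N$. The indices $\pm j$ together make up ``wave $j$''.

\section{Amplitude equations: general features}\label{sec:gen}

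\subsection{Expansion in the field}\label{sub:field}

Let $E$ be a real continuous field on a half-line $t\le t_1$ which satisfies
\begin{equation}
\max_s|\kappa^{(s)}|\int_0^\infty du\,(1+u)\sum_le^{|l|}|E_l(t-u)|\le\tfrac12.\label{small}
\end{equation}
Follow the orbit through $(x,v)$ backwards from time $t$. Its velocity has a
limit $v_\infty$. By (\ref{small}) and Gronwall's inequality, the first
derivatives of its position at time $t-u$ are $O(1+u)$. Hence
$F^{(s)}=F_0^{(s)}(v_\infty)$ is a classical solution of the Vlasov equation in
the field $E$, and $F\to F_0$ in $L^1\cap C^1$ as $t\to-\infty$. If
$\sum_le^{|l|}|E_l|$ decays exponentially, the higher derivatives of the orbit
grow at most polynomially in $u$, and $F\to F_0$ in every $C^m$.

For each species, Duhamel's formula reads
\[
\hat F(t,k,\xi_0)=\delta_{k,0}\hat F_0(\xi_0)-i\kappa\sum_l\int_0^\infty du\,
(\xi_0+ku)E_l(t-u)\hat F(t-u,k-l,\xi_0+ku).
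\]
Iterating $n$ times gives an integral over $0<u_1<\dots<u_n$ containing the
factors $E_{l_j}(t-u_j)$ and
\[
\xi_j=\xi_0+ku_j-\sum_{i<j}l_i(u_j-u_i).
\]
Put $\ell=\sum_i|l_i|$. Then $|\xi_j|\le(|\xi_0|+|k|+\ell)(1+u_j)$. Using
$x^n\le n!\,e^x$ and (\ref{small}), we bound the remainder by
$2^{-n}e^{|\xi_0|+|k|}\|F_0\|_{L^1}$, so the iteration converges.

In the terms of the series $\sum_il_i=k$, and therefore
$\xi_j=\xi_0+\sum_il_i\min(u_i,u_j)$. We use this expression for all orderings of
the $u_i$. Let $P$ be the product of $\xi_1,\dots,\xi_n$ with the factor belonging to
the largest $u_j$ omitted. The omitted factor is $\xi=\xi_0+\sum_il_iu_i$.
Symmetrizing and summing over species gives, for $k\ne0$,
\begin{equation}
\frac1{ik}\sum_s\hat F^{(s)}(t,k,\xi_0)=-\frac1k\sum_{n\ge1}(-i)^n
\sum_{l_1+\dots+l_n=k}I_n,\label{series}
\end{equation}
where
\begin{equation}
I_n=\frac1{n!}\int_{{\mathbb R}_+^n}du\;P(u)\,\hat g_n(\xi)\prod_{i=1}^nE_{l_i}(t-u_i).\label{In}
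\end{equation}
Except where stated otherwise, $\xi_0=0$. We then denote the term of order $n$ in
(\ref{series}) by $S^{(n)}_k$, and put $S=\sum_{n\ge2}S^{(n)}$. Poisson's
equation becomes
\begin{equation}
E_k+K_k*E_k=S_k[E],\qquad K_k(u)=-\frac ik\,\hat g_1(ku).\label{volt}
\end{equation}

\subsection{Mode amplitudes}

Let $D_k=1+\tilde K_k$, so that $D_k(\lambda)=\Lambda_k(i\lambda/k)$ for $k>0$.
The residue of $1/D_{k_j}$ at $\lambda_j$ is $\varrho_j=ik_j^3/G'(z_j)$ for
$j>0$, and $\varrho_{-j}=\varrho_j^*$. Define $R_k$ by
\begin{equation}
\frac1{D_k(\lambda)}=1+\sum_{j:\,k_j=k}\frac{\varrho_j}{\lambda-\lambda_j}+\tilde R_k(\lambda).\label{pf}
\end{equation}
In a fixed neighborhood of $\lambda_j$ within $\re\lambda\ge0$, the quotient
$D_{k_j}/(\lambda-\lambda_j)$ is uniformly smooth and bounded away from zero.
Outside these neighborhoods $|D_k|\ge1/C$ by (H). Moreover $D_k-1$ and $D_k'$ are
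$O((|k|+|\lambda|)^{-2})$. It follows that
$|\tilde R_k|+|\tilde R_k'|\le C/(1+|\lambda|)$ in the right half-plane. By the
Paley--Wiener theorem $(1+u)R_k$ is bounded in $L^2$, and so
\begin{equation}
\|R_k\|_{L^1}\le C\quad\mbox{for all $k\neq0$ and all small $\gamma\ge0$.}\label{RL1}
\end{equation}

We shall solve the system
\begin{equation}
E=\sum_jA_je^{ik_jx}+B,\qquad\dot A_j=\lambda_jA_j+\varrho_jS_{k_j}[E],\qquad
B_k=S_k+R_k*S_k.\label{sys}
\end{equation}
Its bounded solutions satisfy (\ref{volt}). To see this, let
$Q_j(u)=-\int_0^\infty e^{-\lambda_ju'}K_{k_j}(u+u')\,du'$. Then $Q_j(0)=1$,
$Q_j'=\lambda_jQ_j+K_{k_j}$, and $\tilde Q_j=D_{k_j}/(\lambda-\lambda_j)$.
Integration by parts gives
\[
A_j+K_{k_j}*A_j=Q_j*(\dot A_j-\lambda_jA_j)=\varrho_jQ_j*S_{k_j}.
\]
The left side of (\ref{volt}) is therefore the convolution of $S_k$ with a
finite measure whose Laplace transform is $1$, by (\ref{pf}). Consequently every
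real solution of (\ref{sys}) which obeys (\ref{small}) gives an exact solution of
(\ref{vp}).

We write $A_j=a_je^{-ik_jv_jt}$ and call $a_j$ the envelope. The relation of
$A_j$ to the amplitudes used in (II) is given in Section \ref{sub:proj}.

\section{Singularities in the couplings}\label{sec:sing}

\subsection{A bound valid at every order}

Fix $t$, $n\ge2$, and nonzero integers $l_i$ with sum $k\ne0$. For $0<\nu\le1$ let
\[
\phi_l(u)=(1+\nu u)^{-2-|l|/2}.
\]
We regard (\ref{In}) as a multilinear form and write its $i$th factor as
$e^{il_i\bar v_iu_i}e_i(u_i)$, with $\bar v_i$ real.

\begin{lemma}\label{lem:main}
Suppose $|\partial^me_i|\le\theta^m\phi_{l_i}$ for $0\le m\le q$, where
$\theta\ge\nu$. Then the following hold.

{\rm(a)} For $q=0$, $|I_n|\le C^n\nu^{2-2n}$.

{\rm(b)} If $q=1$ or $2$, and two of the $\bar v_i$ differ by at least $d$, then
$|I_n|\le C^n\nu^{2-2n}(\theta\ell)^q$.

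{\rm(c)} If $q=1$ and all $\bar v_i$ equal $\bar v$, then
\[
|I_n-2\pi g_n(\bar v)I_n^0|\le C^n\nu^{2-2n}\theta\ell,\qquad
I_n^0=\frac1{n!}\int_{{\mathbb R}_+^n}du\,P\,\delta(\xi)\prod_ie_i(u_i).
\]
Here $|I_n^0|\le C^n\nu^{2-2n}$, and $I_n^0=0$ if all $l_i$ have the same sign.
\end{lemma}

\begin{proof}
Put $y_i=1+\nu u_i$ and $\Sigma=\sum_i|l_i|\log y_i$. From
$x\le(1+x)\log(1+x)$ we get $\nu\min(u_i,u_j)\le y_j\log y_i$. Hence
\[
|\xi_j|\le\nu^{-1}y_j\Sigma,\qquad
\prod_i\phi_{l_i}(u_i)\le e^{-\Sigma/4}\prod_iy_i^{-9/4}.
\]
Let $\Phi=P\prod e_i$, extended by zero to ${\mathbb R}^n$. This function is
continuous, because $\xi_i=0$ when $u_i=0$ and $\xi_i=\xi_j$ when $u_i=u_j$.
Away from these walls each $\xi_j$ is linear, with partial derivatives at most
$\ell$ in modulus. Since $\Sigma^me^{-\Sigma/4}\le4^mm!$, the partial derivatives of order
$m\le q$ there satisfy
\begin{equation}
|\partial^m\Phi|\le(\theta\ell)^m\cW,\qquad
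\cW=n!\,C^n\nu^{1-n}\prod_iy_i^{-5/4}.\label{maj}
\end{equation}
For $\psi\in L^1$, integrating first in $u_1$ gives
\begin{equation}
\int_{{\mathbb R}_+^n} du\,\cW\,|\psi(\xi)|\le n!\,C^n\nu^{2-2n}\|\psi\|_{L^1}.\label{int}
\end{equation}
The same bound holds with $\psi=\delta$. On a wall, $\xi$ is still a nonzero linear form with
integer coefficients, since $n\ge2$ and $k\ne0$. The integral over a wall
has one variable fewer, so it obeys (\ref{int}) with an extra factor $\nu$. As
$\|(1+|\xi|)\hat g_n\|_{L^1}\le C^n$, we obtain (a) and the bound on $I_n^0$.

For (b), suppose $|\bar v_a-\bar v_b|\ge d$ and set
${\cal D}=l_a^{-1}\partial_{u_a}-l_b^{-1}\partial_{u_b}$. This derivative
annihilates $\hat g_n(\xi)$ and multiplies $\exp(i\sum l_i\bar v_iu_i)$ by
$i(\bar v_a-\bar v_b)$. Integrate by parts $q$ times. Since $\Phi$ is continuous,
${\cal D}\Phi$ is a function, bounded by (\ref{maj}). The measure ${\cal D}^2\Phi$ consists of
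a function bounded by (\ref{maj}) and of jumps of size at most $C\theta\ell\,\cW$
on at most $2n$ walls. Now (\ref{int}) and $\nu\le\theta$ give (b).

For (c), write
\[
e^{i\bar v\xi}\hat g_n(\xi)=2\pi g_n(\bar v)\,\delta(\xi)+\psi'(\xi),
\]
where on each half-line $\psi$ is the primitive that vanishes at infinity. Then
$\|\psi\|_{L^1}\le\|\xi\hat g_n\|_{L^1}$, and one integration by parts in $u_1$
gives the error bound. If all $l_i$ have the same sign, then $\xi\ne0$ in the
open orthant and $I_n^0=0$.
\end{proof}

We call $2\pi g_n(\bar v)I_n^0$ the {\em resonant part} of $I_n$. Only terms built
from a single wave have one.

The lemma extends to $\xi_0=ku_0$ with $u_0>0$, provided $q\le1$ and the bounds
are multiplied by $e^{\nu|k|u_0/4}$. Indeed $\Sigma$ is replaced by
$\Sigma+\nu|k|u_0$ in the bound on $\xi_j$. The function $\Phi$ now jumps at
$u_i=0$, but the resulting wall terms carry the factor $\nu\le\theta$.

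\subsection{The cubic self-interaction}

Consider the cubic terms of wave $j>0$ at wavenumber $k=k_j$. For
$(l_1,l_2,l_3)=(k,k,-k)$ the delta function sets $u_3=u_1+u_2$, and then
$P=k^2\min(u_1,u_2)^2$. There are three arrangements of the $l_i$. For a real
field the resonant part of $S^{(3)}_k$ due to this wave is therefore
$-2\pi i\,g_3(v_j)e^{-ikv_jt}\cH(a_j)$, where
\begin{equation}
\cH(a)(t)=\frac12\int_0^\infty\!\!\int_0^\infty du\,du'\,\min(u,u')^2\,
a(t-u)\,a(t-u')\,a^*(t-u-u').\label{H}
\end{equation}
This is the operator of Refs.~\cite{hick,bbp}. Its contribution to $\dot a_j$ is
$c_j\cH(a_j)$, with
\begin{equation}
c_j=\frac{2\pi k_j^3\,g_3(v_j)}{G'(z_j)}.\label{cj}
\end{equation}
We note that $\cH(e^{\gamma t})=e^{3\gamma t}/(64\gamma^4)$.

\section{Nonlinear scalings}\label{sec:scal}

Define the amplitude scale $\epsilon$ by
\begin{equation}
\epsilon=\frac{\gamma^{5/2}}{\mu^{1/2}}\le\gamma^2,\qquad
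\mu=\gamma+\max_{j,s}|\kappa^{(s)}\partial_vF_0^{(s)}(v_j)|.
\end{equation}
Generically $\mu\asymp1$ for mobile ions, and $\epsilon\asymp\gamma^{5/2}$. For
fixed ions the relation $\im G(z_j)=0$ gives $g_1(v_j)=O(\gamma)$, and
$\epsilon\asymp\gamma^2$. The mass ratios may depend on $\gamma$, so the crossover
between the two is covered as well.

In this section $A_j$ and $A_{-j}$ are independent complex variables, and
$|A|=\max_j|A_j|$. Physical solutions have $A_{-j}=A_j^*$.

\begin{theorem}\label{th:all}
Assume {\rm(H)}. There are $r,C>0$, independent of $\gamma$, with the following
properties.

{\rm(i)} For $\alpha\in{\mathbb C}^{2N}$ with $|\alpha|\le r\epsilon$, the system
{\rm(\ref{sys})} has a solution on $t\le0$ with $A(0)=\alpha$. It is holomorphic in
$\alpha$ and decays exponentially as $t\to-\infty$. On the unstable manifold
formed by these solutions,
\[
\dot A_j=\lambda_jA_j+Z_j(A),\qquad|Z_j(A)|\le C\gamma|A|^2/\epsilon,
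\]
with $Z_j$ holomorphic. In particular every coefficient of degree $n$ is at most
$C\gamma(r\epsilon)^{1-n}$.

{\rm(ii)} For $j=1,\dots,N$ there is a power series
${\cal E}_j(\zeta,\zeta')=\zeta+\zeta'+\cdots$, convergent for
$|\zeta|,|\zeta'|\le2r\epsilon$, such that
\[
E^{(j)}={\cal E}_j\left(\zeta_je^{\lambda_jt+ik_jx},\ \zeta_{-j}e^{\lambda_j^*t-ik_jx}\right)
\]
is by itself an exact solution of {\rm(\ref{volt})}. After a holomorphic change of
variables $\zeta=\alpha+O(|\alpha|^2/\epsilon)$, the field in {\rm(i)} satisfies
\begin{equation}
\Big|E-\sum_{j=1}^NE^{(j)}\Big|\le C|\alpha|^2/\gamma\qquad\mbox{for all $x$ and all $t\le0$.}\label{super}
\end{equation}

{\rm(iii)} The amplitudes of {\rm(II)}, divided by $ik_j$, are holomorphic functions
of the form $A_j+O(|A|^2/\epsilon)$. The amplitude equations in those variables
therefore also converge on a polydisc of radius $\epsilon/C$.
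\end{theorem}

The relative error in (\ref{super}) is $O(\gamma^{3/2})$ for generic mobile ions and
$O(\gamma)$ for fixed ions.

\subsection{Convergence of the amplitude equations}

Let $\sigma=\gamma/(2M\max k_j)$, so that $\sigma|k_j|\le\gamma_j/2$. For fields,
and for pairs $U=(a,B)$ of envelopes and a remainder, define
\begin{eqnarray*}
\|E\|&=&\sum_l\sup_{t\le0}e^{|l|(1-\sigma t)}|E_l(t)|,\\
\|U\|_*&=&\sum_j\sup_{t\le0}e^{-\sigma|k_j|t}\left(|a_j|+\gamma^{-1}|\dot a_j|\right)+\gamma^{-1}\|B\|.
\end{eqnarray*}
We apply Lemma \ref{lem:main} with $\nu=2\sigma/5$ and $\theta=\gamma$, noting that
$e^{-\sigma|l|u}\le\phi_l(u)$. Since $|k|\le\ell$, the weight of the output is at
most the product of the weights of the factors.

Expand each argument of $S^{(n)}(U_1,\dots,U_n)$ into its waves and its
remainder, taking $\|U_i\|_*=1$. The terms containing a remainder contribute at
most $C^n\gamma^{3-2n}$, by (a). In all other terms $\ell\le Cn$. Those containing
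two different waves contribute at most $C^n\gamma^{3-2n}$, by (b) and Lemma
\ref{lem:sep}. The same bound holds for the errors in (c).

The resonant parts remain. They vanish for $n=2$, because $k\ne0$ forces
$l_1=l_2$. For $n\ge3$ they are at most $C^n\mu\gamma^{2-2n}$. Since
$\epsilon\le\gamma^2$ and $\mu\gamma^{-4}=\gamma\epsilon^{-2}$, we conclude that
\begin{equation}
\|S^{(n)}(U_1,\dots,U_n)\|\le\gamma\,(C/\epsilon)^{n-1}\prod_i\|U_i\|_*.\label{multi}
\end{equation}

With $A(0)=\alpha$, the system (\ref{sys}) reads
\begin{equation}
U=U^0(\alpha)+\cG S[U],\label{fix}
\end{equation}
where $U^0=(\alpha_je^{\gamma_jt},0)$ and
\[
\cG S=\left(-\varrho_j\int_t^0dt'\,e^{\gamma_j(t-t')+ik_jv_jt'}S_{k_j}(t'),\ \ S+R*S\right).
\]
By (\ref{RL1}) and the choice of $\sigma$, we have $\|\cG S\|_*\le C\|S\|/\gamma$. Hence
$\cG S[\,\cdot\,]$ has Lipschitz constant at most $1/2$ on a ball $\|U\|_*\le r_0\epsilon$. For
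small $r$, equation (\ref{fix}) has a unique solution $U(\alpha)$ in this ball. It is holomorphic
in $\alpha$, and $\|U\|_*\le C|\alpha|$. Physical data give a real field by
uniqueness. The left side of (\ref{small}) is at most $C\|E\|/\gamma^2\le Cr$.

Set $Z_j(\alpha)=\varrho_jS_{k_j}[U(\alpha)](0)$. The bound on $Z_j$ follows from
(\ref{multi}), and the bound on its coefficients from Cauchy's estimates. For
$t_1<0$ the translate $(A(t+t_1),B(t+t_1))$ has no larger norm and solves
(\ref{fix}) with data $A(t_1)$. Thus $\dot A_j=\lambda_jA_j+Z_j(A)$ as long as
$|A|\le r\epsilon$. This remains true for all $t\le0$, since $|Z_j|\le\gamma_j|A|/2$ when
$r$ is small. Part (i) is proved.

One iteration of (\ref{fix}) shows that the coefficient of $A_j^2A_{-j}$ in $Z_j$
is $c_j/(64\gamma_j^4)+O(\gamma^{-3})$. As in (I), the exponent $5/2$ cannot be
lowered when $c_j$ has a nonzero limit.

\subsection{Superposition of single waves}

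Fix $j>0$. We seek a solution $W_j=\sum U_{pq}\,\zeta_j^p\zeta_{-j}^q$ in which the
field of $U_{pq}$ is a multiple of $e^{\lambda_{pq}t+ilx}$, with
\[
l=(p-q)k_j,\qquad\lambda_{pq}=(p+q)\gamma_j-ilv_j.
\]
We take $U_{10}$ and $U_{01}$ to be the linear modes, and $U_{pp}=0$. For $p+q\ge2$
the corresponding coefficient of $S$ has the same exponential form and is determined by lower
orders. We solve (\ref{sys}) by setting $B=S+R*S$ and
$A_i=\varrho_iS_{k_i}/(\lambda_{pq}-\lambda_i)$ for each $i$ with $k_i=l$.

If $i=\pm j$, the denominator is $(p+q-1)\gamma_j$. Otherwise its modulus is at
least $d$. So this solution operator obeys the same bound as $\cG$. By
(\ref{multi}), the series $\sum\|U_{pq}\|_*z^{p+q}$ is majorized by the solution
$m(z)$ of
\[
m=Cz+C\sum_{n\ge2}(C/\epsilon)^{n-1}m^n .
\]
It therefore converges, and is $O(z)$, for $0\le z\le\epsilon/C$. This constructs
${\cal E}_j$.

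Let $\bar U=\sum_jW_j$, and let $\alpha=\zeta+O(|\zeta|^2/\epsilon)$ be its
amplitudes at $t=0$. This map is invertible on a polydisc of radius $\epsilon/C$.
By linearity, $\bar U=U^0(\alpha)+\cG\sum_jS[W_j]$.

The difference $S[\bar U]-\sum_jS[W_j]$ consists of the terms whose factors come
from at least two different $W_j$. Expand the factors into monomials, of degrees
$m_i$. Lemma \ref{lem:main}(b) applies with two derivatives and
$\theta=\gamma\max m_i$, and $(\theta\ell)^2\le C^n\gamma^2\prod m_i^4$. Halving
the radius absorbs the factors $m_i^4$. Thus
\[
\Big\|S[\bar U]-\sum_jS[W_j]\Big\|\le\sum_{n\ge2}C^n\gamma^{4-2n}|\zeta|^n\le C|\zeta|^2 .
\]
The contraction property now gives $\|U(\alpha)-\bar U\|_*\le C|\zeta|^2/\gamma$.
After decreasing $r$, this proves (ii).

\subsection{The projected amplitudes}\label{sub:proj}

In (II) the amplitude of a mode is the projection of $F-F_0$ on the adjoint
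eigenfunction. Using $(v-z)^{-1}=ik\int_0^\infty e^{-ik(v-z)u_0}du_0$, we write this
projection as
\[
-\frac1{\Lambda'_{k_j}(z_j)}\sum_s\int dv\,\frac{F^{(s)}_{k_j}}{v-z_j}
=\varrho_j\int_0^\infty du_0\,e^{-\lambda_ju_0}\sum_s\hat F^{(s)}(t,k_j,k_ju_0).
\]
Divide by $ik_j$, set $t=0$, and insert (\ref{series}) with $\xi_0=k_ju_0$. The
term $n=1$ is $\varrho_jQ_j*E_{k_j}$. It equals $\alpha_j+O(|\alpha|^2/\epsilon)$,
because $\varrho_j\tilde Q_j(\lambda_i)=\delta_{i,j}$ when $k_i=k_j$.

The proof of (\ref{multi}) used only $q\le1$, so the extension of Lemma
\ref{lem:main} applies. The sum of the terms with $n\ge2$ is thus holomorphic in
$\alpha$ and at most $C\gamma\epsilon^{-1}|\alpha|^2e^{\gamma_ju_0/2}$. Integration
in $u_0$ gives (iii), and completes the proof of Theorem \ref{th:all}. \qed

\section{Growth beyond the single mode scaling}\label{sec:beyond}

We now follow the shortest waves. Solutions of period $2\pi/\max k_j$ form an
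invariant subspace in which only the modes of largest wavenumber are critical.
We restrict to this subspace and rescale $x$ and $v$. {\em Throughout this section,
therefore, $k_1=\dots=k_N=1$, all fields are real, and wave $1$ has the largest
growth rate, $\gamma_1=\gamma$.} The value $\gamma=0$ is allowed unless excluded.

\subsection{A reduced equation valid up to amplitudes of order one}\label{sub:red}

For a positive function $w(t)$ on a half-line $t\le t_1$, define
\begin{equation}
\nu=\gamma+w^{2/5},\qquad h=w/\nu^2,\qquad\Omega=\nu wh^2=w^3/\nu^3.\label{nu}
\end{equation}
If $w$ is the size of the wave, then $\nu$ is its expected rate of growth and $h$ is
the displacement of a resonant particle. All three quantities increase with $w$.
The ratio $h/w^{1/5}$ is nondecreasing in $w$ and at most $1$, and $h^2\le\nu$.

Fix $0<c_0\le1/2$, and a small number $h_*$ to be chosen below. We call $w$ {\em admissible}
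if it is piecewise $C^1$, $\dot w\ge c_0\nu w$, and $w\le(h_*/3)^5$. Integrating
$\dot w\ge c_0\gamma w$ or $\dot w\ge c_0w^{7/5}$, according to which term of $\nu(t)$ is
larger, gives
\[
w(t-u)\le w(t)\,y^{-5/2},\qquad h(t-u)\le h(t)\,y^{-1/2},\qquad y=1+c_0\nu(t)u/5 .
\]
We introduce the norm
\[
\|E\|_w=\sum_l\sup_t|E_l|/\omega_l,\qquad\omega_l=w\,(h/h_*)^{|l|-1}.
\]
Then $\omega_l(t-u)\le\omega_l(t)y^{-2-|l|/2}$, so Lemma \ref{lem:main} applies at
each time with $c_0\nu(t)/5$ in place of $\nu$. For factors of unit norm, part (a) gives
\begin{equation}
|I_n|\le C^nh_*^{n-1}\,w\,(h/h_*)^{\ell-1}\le C^nh_*^{n-1}\omega_k.\label{crude}
\end{equation}
If $k=\pm1$, then $\ell$ is odd and so $\ell\ge3$.

Let ${\cal B}_w$ be the set of continuous $(A,B)$ with $|A_j|\le4w$ and
$\|B\|_w\le1$. On this set $S$ and $S+R*S$ have norm and Lipschitz constant at most
$Ch_*$. The left side of (\ref{small}) is also at most $Ch_*$. For a finer estimate,
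put
\[
\Theta=1+\max_j\sup_t\frac{|\dot a_j|}{\nu w}+\|B/\nu\|_w .
\]

\begin{lemma}\label{lem:fine}
On ${\cal B}_w$ we have
\begin{equation}
\|S/\nu\|_w\le C+Ch_*\Theta,\qquad
\Big|S_1-\sum_{j=1}^N\frac{c_j}{\varrho_j}\,e^{-iv_jt}\,\cH(a_j)\Big|\le\frac{C\Theta}{h_*}\,\Omega,\label{fine}
\end{equation}
where $C$ depends on $c_0$ but not on $h_*$ or $w$.
\end{lemma}
\begin{proof}
The terms containing $B$, the terms containing two different waves, and the errors
in Lemma \ref{lem:main}(c) all obey (\ref{crude}) with an extra factor $\Theta\nu$.
Their sum satisfies both bounds; for the second we use $\ell\ge3$.

A nonzero resonant part of order $n$ has $|k|\le n-2$. Its size is at most
\[
C^nwh^{n-1}\le C^n\nu wh^{n-3}\le C^nh_*^{n-3}\nu\,\omega_k .
\]
This gives the first bound. For $k=1$ the order is odd. The cubic resonant parts are
those subtracted in (\ref{fine}), and the rest sum to $O(wh^4)=O(\Omega)$.
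\end{proof}

We now fix $h_*$, depending on $c_0$, so that the multiples $Ch_*$ arising here and in the
next proof are less than $1/4$. After that, constants may depend on $h_*$.

\begin{lemma}\label{lem:red}
Let $\gamma>0$, and let $(A,B)\in{\cal B}_w$ solve {\rm(\ref{sys})}. Then
$|B_1|\le C\nu w$. The functions
\[
b_i=a_i-\sum_{1\le j\le N,\ j\ne i}\frac{\varrho_ic_j}{\varrho_j}\,
\frac{e^{i(v_i-v_j)t}}{i(v_i-v_j)}\,\cH(a_j),\qquad1\le i\le N,
\]
satisfy $b_i=a_i+O(wh^2)$ and
\begin{equation}
\dot b_i=\gamma_ib_i+c_i\cH(b_i)+O(\Omega).\label{red}
\end{equation}
\end{lemma}
\begin{proof}
Since $\nu\ge\gamma>0$, the number $\Theta$ is finite. Equations (\ref{sys}) and (\ref{fine}) give
$\Theta\le C+Ch_*\Theta$, so $\Theta\le C$. Hence $\cH(a_j)=O(wh^2)$ and
$d\cH(a_j)/dt=O(\Omega)$.

Insert the second estimate in (\ref{fine}) into the equation for $a_i$. The terms
with $j\ne i$ are cancelled in $\dot b_i$ up to $O(\Omega)$. Replacing $a_i$ by $b_i$
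in the two remaining terms costs $O(\gamma wh^2+wh^4)=O(\Omega)$.
\end{proof}

The error in (\ref{red}) is smaller than the natural size $wh^2$ of the cubic term by the factor $\nu$.
This factor stays small until the amplitude is of order one.

\subsection{A discontinuous transition}

\begin{theorem}\label{th:jump}
Assume {\rm(H)}. Suppose that $\re c_1$ has a positive limit and that
$\im c_1=O(\gamma)$. Then there is $e_0>0$, independent of $\gamma$, such that for
every small $\gamma>0$ the system {\rm(\ref{vp})} has a solution with
\[
F(t)\to F_0\mbox{ in every $C^m$ as }t\to-\infty,\qquad\sup_t|E_1(t)|\ge e_0 .
\]
\end{theorem}

Write $c=\re c_1$ and $b_1=X+iY$. The cubic term promotes growth as long as the phase of
$b_1$ does not drift. To control the drift we compare $Y$ with
\[
V=\gamma X+c\,\cH(X).
\]
For a constant $L\ge1$ we shall propagate the conditions
\begin{eqnarray}
&&X>0,\qquad\tfrac12c\,\cH(X)\le\dot X-\gamma X\le2c\,\cH(X),\label{C1}\\
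&&|Y|,\ |b_2|,\ \dots,\ |b_N|\le LV.\label{C2}
\end{eqnarray}
In the next two lemmas, $\nu$, $h$ and $\Omega$ are given by (\ref{nu}) with $w=X$.

\begin{lemma}\label{lem:soft}
If {\rm(\ref{C1})} holds for $t\le t_1$, then on this half-line
\[
\dot X\asymp V\asymp\nu X,\qquad\cH(X)\asymp Xh^2,\qquad X(t-u)\ge e^{-C\nu(t)u}X(t).
\]
The constants depend only on upper and lower bounds for $c$.
\end{lemma}
\begin{proof}
Since $\dot X\ge\gamma X$, the function $X$ increases from zero. Define $T$ by
$X(t-T)=X(t)/2$. Restricting (\ref{H}) to $u,u'\le T/4$ shows that
$\cH(X)\ge T^4X(t)^3/C$ on $[t-T/2,t]$. Integrating (\ref{C1}) over this interval
gives $X(t)\ge T^5X(t)^3/C$, that is, $T\le CX(t)^{-2/5}$.

Summing the times of successive halvings gives
$X(t-u)\le CX(t)(1+X(t)^{2/5}u)^{-5/2}$. Also $X(t-u)\le e^{-\gamma u}X(t)$. Together
these yield $X(t-u)\le CX(t)(1+\nu u)^{-5/2}$. Hence $\cH(X)\le CXh^2$ and
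$\dot X\le C\nu X$.

As $\nu$ is increasing, the stated lower bound on $X(t-u)$ follows, and it gives
$\cH(X)\ge Xh^2/C$. Finally, $\gamma+h^2\asymp\nu$, because either $\gamma\ge\nu/2$ or
$X^2\ge(\nu/2)^5$.
\end{proof}

We choose the constant $c_0\le1/2$ of Section \ref{sub:red} so that (\ref{C1}) implies
$\dot X\ge c_0\nu X$. This fixes the constant in (\ref{red}), independently of $L$.

\begin{lemma}\label{lem:cone}
There are $L\ge1$ and $\nu_*>0$, independent of $\gamma$, with the following property.
Suppose that {\rm(\ref{red})}--{\rm(\ref{C2})} hold for $t\le t_1$ and that
$\nu(t_1)\le\nu_*$. Then the inequalities {\rm(\ref{C1})} and {\rm(\ref{C2})} are strict at $t_1$.
\end{lemma}
\begin{proof}
We shall take $L^2\nu_*\le1$, so that the constants below do not depend on $L$. By
(\ref{C2}), $|Y|\le CL\nu X$. The terms of $\cH(X+iY)$ that are quadratic or cubic in
$Y$ are therefore $O(\Omega)$. So is the term containing $\im c_1$. The real part of
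(\ref{red}) becomes
\begin{equation}
\dot X=V+O(\Omega).\label{X}
\end{equation}
Since $\Omega\le C\nu\cH(X)$, this makes (\ref{C1}) strict for small $\nu_*$.

Define the positive kernels
\begin{eqnarray*}
m_1(u)&=&c\int_0^\infty du'\,\min(u,u')^2X(t-u')X(t-u-u'),\\
m_2(u)&=&\frac c2\int_0^udu'\,\min(u',u-u')^2X(t-u')X(t-u+u').
\end{eqnarray*}
They come from varying the two unconjugated factors and the conjugated factor in
(\ref{H}), respectively. The imaginary part of (\ref{red}) is
\begin{equation}
\dot Y=\gamma Y+\int_0^\infty du\,(m_1-m_2)\,Y(t-u)+O(\Omega).\label{Y}
\end{equation}
Next differentiate $V$ and use (\ref{X}). We have
$\int(m_1+m_2)\,\Omega(t-u)\,du\le3c\,\nu h^2\cH(X)\le C\nu\Omega$, and therefore
\begin{equation}
\dot V=\gamma V+\int_0^\infty du\,(m_1+m_2)\,V(t-u)+O(\nu\Omega).\label{V}
\end{equation}

The two kernels overlap. For $1\le\nu u\le2$, Lemma \ref{lem:soft} gives
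$m_1,m_2\ge X^2/(C\nu^3)$ and $V(t-u)\ge\nu X/C$. Thus
\[
\int_0^\infty du\,\big(m_1+m_2-|m_1-m_2|\big)V(t-u)\ge\Omega/C.
\]
Suppose that $|Y|=LV$ at $t_1$. Then (\ref{C2}), (\ref{Y}) and (\ref{V}) imply
\[
\frac d{dt}\big(|Y|-LV\big)\le\left(-L/C+CL\nu+C\right)\Omega .
\]
The right side is negative if we take first $L$ large and then $\nu_*$ small. This
contradicts $|Y|\le LV$ for $t<t_1$.

For $j\ge2$, equations (\ref{red}) and (\ref{C2}) give $d|b_j|/dt\le\gamma|b_j|+C\Omega$
wherever $b_j\ne0$. The same contradiction excludes $|b_j|=LV$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:jump}]
We first construct the solution near $t=-\infty$, for fixed $\gamma$. The weight
$w=\frac12e^{\gamma t}$ is admissible on $t\le t_0$ when $t_0$ is sufficiently
negative. On ${\cal B}_w$ consider the map
\[
A_j\mapsto\delta_{j,1}e^{\lambda_1t}+\varrho_j\int_{-\infty}^tdt'\,e^{\lambda_j(t-t')}S_1(t')\quad(j>0),
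\qquad B\mapsto S+R*S .
\]
By (\ref{crude}) with $\ell\ge3$, both $S_1$ and its Lipschitz constant are
$O(e^{3\gamma t})$, with a constant depending on $\gamma$. The map is therefore a
contraction of ${\cal B}_w$ for sufficiently negative $t_0$. Its fixed point has
$b_j=\delta_{j,1}e^{\gamma t}+O(e^{3\gamma t})$.

As $t\to-\infty$ we have $\nu\to\gamma$ and $\cH(X)\sim Xh^2/64$. In view of
(\ref{red}), for small $\gamma$ there is thus a time $t_1$ such that
\begin{equation}
\mbox{(\ref{C1}) and (\ref{C2}) hold,}\quad|A_j|\le2X,\quad\|B\|_X\le1\qquad\mbox{on }t\le t_1.\label{ind}
\end{equation}
For the last condition we used $X\ge w$, which implies $\|B\|_X\le\|B\|_w$.

Let $w_*>0$ be small and independent of $\gamma$. We claim that if (\ref{ind}) holds and
$X(t_1)\le w_*$, then it holds up to $t_1+\Delta$, for a fixed $\Delta>0$.

Take $w=X$ for $t\le t_1$, and continue $w$ by $\dot w=c_0\nu w$. This weight is
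admissible up to $t_1+\Delta$, with $w\le2w_*$. Consider the elements of ${\cal B}_w$ that
agree with the solution for $t\le t_1$. On this set, the map that replaces $B$ by $S+R*S$
and $A_j$ by $A_j(t_1)+\int_{t_1}^t(\lambda_jA_j+\varrho_jS_{k_j})\,dt'$ has Lipschitz
constant at most $C\Delta+1/4$. For small $\Delta$ it maps the set into itself. Hence the solution
extends, and Lemma \ref{lem:red} applies to the extension.

As long as (\ref{C1}) holds, $\dot X\ge c_0(\gamma+X^{2/5})X$, and so $X\ge w$. Then
(\ref{red}) is valid with $\Omega$ computed from $X$. Also $X\le5w\le10w_*$, so that
$\nu\le\nu_*$. By Lemma \ref{lem:cone} and continuity, (\ref{C1}) and (\ref{C2}) persist
over the whole step. Finally, $\|B\|_X\le\|B\|_w\le1$ and $|A_j|\le(1+CL\nu)X\le2X$. This
proves the claim.

Since $\dot X\ge\gamma X$, finitely many steps bring $X$ above $w_*$. At that time
\[
|E_1|\ge|A_1|-\sum_{j=2}^N|A_j|-|B_1|\ge(1-CL\nu)X\ge w_*/2 .
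\]
The convergence to $F_0$ follows from Section \ref{sub:field}.
\end{proof}

By uniqueness in (\ref{fix}), this solution lies on the manifold of Theorem
\ref{th:all} at early times. The proof also gives the growth law
$\dot X\asymp\gamma X+X^{7/5}$. The field therefore passes from $\gamma^{5/2}$ to $e_0$
in a time of order $1/\gamma$.

\subsection{Ion-driven waves: an example}

The condition on $\im c_1$ holds at the first onset of instability. Suppose that the
equilibrium and the mass ratios are Lipschitz in $\gamma$, and that the threshold equilibrium has no growing mode
at any real wavenumber. Then $G'(v_1)$ is real at threshold, since otherwise $G$
would take positive values at points of the upper half-plane near $v_1$. Hence $\im c_1=O(\gamma)$.

For electrons and one ion species with $\kappa^{(i)}=\kappa\in(0,1)$, the relation
$g_1(v_1)=0$ at threshold gives
\[
c_1=-2(1-\kappa^2)\gamma_e,\qquad
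\gamma_e=-\pi\kappa^{(e)}\partial_vF_0^{(e)}(v_1)/G'(v_1).
\]
Here $\gamma_e$ is the electron contribution to the growth rate. At such an onset, Theorem \ref{th:jump}
therefore applies whenever the ions drive the wave and the electrons damp it.

For an explicit case take $0<\kappa\le3/4$ and $F_M=e^{-v^2/2}/\sqrt{2\pi}$, and set
\[
\kappa F_0^{(i)}=\vartheta(v^2-2)^2F_M,\qquad
-F_0^{(e)}=\left[(1-\vartheta)(v^2-2)^2+4-\eta\right]F_M .
\]
The choice $\vartheta=\kappa(7-\eta)/(3+3\kappa)\le1$ makes the plasma neutral. We find
$g_1=-v[(v^2-4)^2-\eta]F_M$.

At $\eta=0$ we have $vg_1\le0$. Then $zG(z)=\int vg_1/(v-z)\,dv$ has negative imaginary
part for $\im z>0$, and there is no growing mode. Real roots can occur only at
$v=0,\pm2$. Gaussian moments give
\[
G(0)=-11,\qquad G(\pm2)=1,\qquad G'(\pm2)=\mp4 .
\]
So there are exactly two critical waves, with $k=1$ and phase velocities $\pm2$. Since $G$ is
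entire, the roots depend smoothly on $\eta$, and
\[
\gamma_1=\gamma_2=\frac\pi2F_M(2)\,\eta+O(\eta^2),\qquad
c_1=4\pi\vartheta(1-\kappa^2)F_M(2)+O(\eta).
\]
This is a reflection-symmetric instability with complex eigenvalues, for which (II)
predicts saturation at $\gamma^{5/2}$. By Theorem \ref{th:jump} the field reaches
order one. The range of $\kappa$ includes the mass ratio of hydrogen.

\subsection{Nonlinear instability at threshold}

The next result needs no condition on the phase of $c_1$.

\begin{theorem}\label{th:thr}
Let $F_0$ be a threshold equilibrium as in {\rm(H)}, with $N=1$ and $c_1\ne0$. Then
there are $\alpha_0>0$, $\chi\in{\mathbb R}$, and a classical solution of
{\rm(\ref{vp})} such that, as $t\to-\infty$,
\[
F(t)\to F_0\mbox{ in }L^1\cap C^1,\qquad
E_1(t)=\alpha_0|t|^{-5/2-i\chi}e^{-iv_1t}(1+o(1)).
\]
In particular $F_0$ is nonlinearly unstable, although it has no growing mode.
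\end{theorem}

\begin{proof}
We start from the self-similar form $a^0=\alpha_0|t|^{-5/2-i\chi}$ of
Refs.~\cite{gl,bbp}. It solves $\dot a=c_1\cH(a)$ on $t<0$ precisely when
$\alpha_0^2\,c_1J(i\chi)=1$, where
\[
J(p)=\frac1{5+2p}\int_0^\infty\!\!\int_0^\infty
\frac{\min(u,u')^2\,e^{-p\varphi}\,du\,du'}{[(1+u)(1+u')(1+u+u')]^{5/2}},\qquad
\varphi=\log\left(1+\frac{uu'}{1+u+u'}\right).
\]
We first show that this condition can be met for every $c_1\ne0$. The function $J$ is
holomorphic for $\re p>0$, is continuous for $\re p\ge0$, and vanishes at infinity.

Let $p\to\infty$ with $|\arg p|\le2\pi/5$. Outside the unit square,
$\varphi\ge\log(1+\min(u,u')/3)$, and that part of the integral is $O(|p|^{-3})$. Inside
it, $\varphi\ge uu'/4$. Scaling $u$ and $u'$ by $|p|^{-1/2}$ and using dominated
convergence, we find that the integral is asymptotic to
$\int\!\!\int\min(u,u')^2e^{-puu'}du\,du'=p^{-2}$.

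Thus $J\sim1/(2p^3)$, and $\arg J$ varies by more than $2\pi$ along a large arc. So
$c_1J(p)$ is real and positive somewhere. Among the points of $\re p\ge0$ where this happens,
choose one at which $c_1J$ is largest. By the open mapping theorem it lies on the
imaginary axis. This gives $\chi$ and $\alpha_0$.

We now correct $a^0$ to an exact solution. Put $\tau=-\log|t|$ and $a=a^0(1+b(\tau))$,
with $|b|+|b'|\le1$ on $\tau\le\tau_0$. For a suitable $c_0$ and sufficiently negative
$\tau_0$, the weight $w=|a^0|$ is admissible, and $\nu\asymp1/|t|$.

By (\ref{fine}), the map $B\mapsto S+R*S$ preserves a fixed ball in the norm $\|B/\nu\|_w$.
On this ball $\|B\|_w\le1$ once $\tau_0$ is sufficiently negative. The estimates behind Lemma \ref{lem:fine} are
multilinear, so they also bound differences. The map is therefore a contraction, and its
fixed point is Lipschitz in $b$ for the norm $\sup(|b|+|b'|)$. The error in the second estimate of (\ref{fine}) is likewise
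Lipschitz in $b$, with constant $O(\Omega)$.

Divide the equation for $a$ by $a^0/|t|$, and regard $b$ as a vector in ${\mathbb R}^2$.
The delays in (\ref{H}), measured in units of $|t|$, become the shifts $\log(1+u)$,
$\log(1+u')$ and $\log(1+u+u')$ in $\tau$. We obtain
\begin{equation}
b'+{\sf m}*b={\cal Q}(b)+{\cal R}(b).\label{b}
\end{equation}
Here ${\sf m}$ is a finite matrix-valued measure on $[0,\infty)$, and ${\cal Q}$ is a sum
of bounded quadratic and cubic forms in the past values of $b$. The term ${\cal R}$ and its Lipschitz
constant are $O(|t|\Omega/w)=O(e^\tau)$.

The function $\det(p+\tilde{\sf m}(p))$ is holomorphic for $\re p>0$ and behaves like $p^2$
at infinity. Choose $p_0\in(0,1)$ so that it has no zero on the line $\re p=p_0$. On
this line $(p+\tilde{\sf m})^{-1}$ and its derivative are square integrable. Hence
$(p+\tilde{\sf m})^{-1}$ is the two-sided Laplace transform of a kernel $\Gamma$ with
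$e^{-p_0\tau}\Gamma\in L^1({\mathbb R})$.

Extend the right side of (\ref{b}) by zero for $\tau>\tau_0$, and convolve it with
$\Gamma$. The resulting map is a contraction of a small ball in the norm
$\sup_{\tau\le\tau_0}e^{p_0(\tau_0-\tau)}(|b|+|b'|)$, once $\tau_0$ is sufficiently negative.
Equation (\ref{b}) involves only past values, so the fixed point solves it for $\tau\le\tau_0$.
Since $b=O(|t|^{-p_0})$ and $B_1=O(\nu w)$, the theorem follows from Section \ref{sec:gen}.
\end{proof}

Starting this solution at a very early time gives a small perturbation of every
equilibrium near the threshold one. Hence, at fixed mass ratios, the size of the disturbance
needed to reach a fixed field strength tends to zero as the threshold is
approached from either side.

\section{Discussion}

The singularities of the amplitude equations identify the level at which nonlinearity
first matters. For smooth equilibria this level is not lowered by the presence of other
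waves. The dispersion relation separates the phase velocities, and any coupling that
involves two of them gains powers of $\gamma$. Equation (\ref{super}) makes precise, during
the growth phase, the superposition picture suggested in (II). It is also consistent with the
weakening of the interaction with increasing velocity separation reported for the
two-mode cubic model.\cite{zal}

This level need not be the one at which growth ends. With mobile ions the displacement
of a resonant particle at amplitude $\gamma^{5/2}$ is only $h\asymp\gamma^{1/2}$. During
the subsequent growth $h\asymp|E|^{1/5}$, so trapping cannot intervene while the field
is small. Theorem \ref{th:jump} proves continued growth of the kind found by Balmforth and
Kerswell,\cite{bk} and carries it to an amplitude independent of $\gamma$. Theorem
\ref{th:thr} establishes a subcritical onset. Subcritical growth in electron-ion plasmas
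was argued on physical grounds by Dupree, in terms of phase-space holes.\cite{dupree}

Two questions remain open. When $c_1$ is negative or has a nonreal limit, we have not shown
that the unstable manifold itself reaches order one; Theorem \ref{th:thr} gives this
conclusion only for a single critical wave and for suitable disturbances whose size vanishes with $\gamma$. The comparison in
Lemma \ref{lem:cone} fails in that case because the envelope does not keep a constant phase. Our results also
say nothing about the state that is eventually reached.

\end{document}
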